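\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\UU}{\mathbb U}
\newcommand{\FF}{\mathbb F}
\newcommand{\GI}{\mathsf{GI}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Fml}{\mathrm{Fml}}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Isomorphism between locally compact groups]{The complexity of isomorphism between locally compact Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
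A locally compact Polish group can be viewed as a point in a standard Borel space. We show that topological isomorphism between such groups is Borel equivalent to isomorphism between countable graphs. This was known for totally disconnected groups; in general the known upper bound was the complete orbit equivalence relation. The result remains true when the groups carry countably many closed relations. We also show that the full complexity occurs among the closed subgroups of $F^\omega$, for every finite nonabelian group $F$. It follows that in any variety of groups, the compact Polish groups either fall into countably many isomorphism types or are exactly as hard to classify as countable graphs.
\end{abstract}

\maketitle

\section{Introduction}

A locally compact Hausdorff group is Polish if and only if it has a countable base. Examples are the countable discrete groups, the Lie groups with countably many components, and the compact metrizable groups. The totally disconnected groups of the last kind are the countably based profinite groups.

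From now on locally compact groups are Polish, and isomorphisms between them are topological unless we say otherwise. For equivalence relations $E,E'$ on standard Borel spaces, $E\le_B E'$ means that some Borel map $f$ satisfies $xEy\Leftrightarrow f(x)E'f(y)$. The relations are \emph{Borel equivalent} if also $E'\le_B E$. We write $\GI$ for isomorphism of countable graphs. Isomorphism of countable structures in any countable signature is Borel reducible to $\GI$ \cite[Section 13.1]{Gao}, and a relation $E\le_B\GI$ is called \emph{classifiable by countable structures}.

Nies \cite{Nies} proved that isomorphism of profinite groups is Borel equivalent to $\GI$. Kechris, Nies and Tent \cite{KNT}, and independently Rosendal and Zielinski \cite{RZ}, extended the upper bound to totally disconnected locally compact groups. For arbitrary locally compact groups, Rosendal and Zielinski obtained a reduction to the complete orbit equivalence relation of Polish group actions. That relation lies strictly above $\GI$ \cite{Hjorth}. We know of no better bound in the literature, even for compact groups.

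Our main result closes this gap: \emph{isomorphism between arbitrary locally compact groups is Borel equivalent to $\GI$} (Theorem~\ref{thm:main}). The same holds for groups equipped with countably many closed relations. Neither local compactness nor the group operation can be omitted. Isomorphism of procountable groups is not classifiable by countable structures by Gao, Nies and Paolini \cite{GNP}, and is in fact universal analytic by Dai et al.\ \cite{Dai}. Homeomorphism of compact metrizable spaces is a complete orbit equivalence relation by Zielinski \cite{Zielinski}.

The earlier reductions to $\GI$ rest on a canonical countable basis of compact open sets, which is no longer available. Malicki \cite{Malicki} has a classification theorem for locally compact \emph{metric} structures, but it concerns isometries, and already $\RR$ and $\RR^2/\mathbb Z^2$ have no compatible metric that is preserved by all their automorphisms. Our main step is to consider all length functions of a certain kind on the group at once. The Gleason--Yamabe theorem provides enough of them to recover the group, and we show that they form a locally compact space under the supremum norm. This gives a canonical metric structure. For structures of the resulting kind we include a direct proof of classifiability, based on Hjorth's local orbits \cite{Hjorth}.

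The lower bound in \cite{Nies,KNT} adapts a construction of Mekler \cite{Mekler}, and uses nilpotent groups of class $2$ and odd prime exponent. By a different construction we show that \emph{for every finite nonabelian group $F$, isomorphism between closed subgroups of $F^\omega$ is Borel equivalent to $\GI$} (Theorem~\ref{thm:hard}). Together, the two results determine the complexity of isomorphism for the compact groups in every variety (Corollary~\ref{cor:var}).

\section{Preliminaries}

\subsection{Approximation by Lie groups}
The only structure theory needed for the upper bound is the following; see \cite[Theorem 1.1.13]{Tao}.

\begin{theorem}[Gleason, Yamabe]\label{thm:GY}
Let $V$ be an open neighbourhood of $1$ in a locally compact group $G$. There are an open subgroup $H\le G$ and a compact normal subgroup $N$ of $H$ such that $N\sub V$ and $H/N$ is a Lie group.
\end{theorem}

\subsection{The Borel space of locally compact groups}\label{ss:space}
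We use the parametrization of \cite{RZ}. Fix a Polish group $\UU$ containing a closed copy of every Polish group, and a compatible left-invariant metric $\partial$ on $\UU$. The locally compact closed subgroups of $\UU$ form a Borel subset of the Effros space of closed subsets of $\UU$.

Given a countable list of arities $n_j$, an \emph{expanded group} is a locally compact group $G$ together with closed relations $R_j\sub G^{n_j}$. Isomorphisms of expanded groups are required to carry each relation onto the corresponding one. The expanded groups form a Borel subset of a product of Effros spaces. The list may be empty, and we usually write just $G$ for an expanded group.

We will use two standard facts \cite[12.13 and 28.8]{Kechris}. Firstly, one can choose a dense sequence in a nonempty closed set as a Borel function of that set. Secondly, if $Z\sub \mathcal X\times\mathcal Y$ is Borel, with $\mathcal X$ standard Borel and $\mathcal Y$ Polish, and all the sections $Z_x$ are compact, then $x\mapsto Z_x$ is a Borel map into the hyperspace of compact subsets of $\mathcal Y$.

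\subsection{Metric structures}
Finite powers of a metric space carry the maximum metric. We write $\bar a\uhr n$ for the first $n$ entries of a tuple $\bar a$. A \emph{$\delta$-chain} is a finite sequence in which consecutive points have distance less than $\delta$.

\begin{definition}
A \emph{ULC structure} (for ``uniformly locally compact'') is a tuple $M=(X,d,(P_j)_j)$ such that $(X,d)$ is a nonempty bounded separable metric space in which all closed balls of radius $2$ are compact, and the $P_j\colon X^{k_j}\to[0,1]$ are countably many $1$-Lipschitz functions. An isomorphism is a bijection preserving $d$ and each $P_j$.
\end{definition}

Note that $X$ is complete. A family $(M_z)$ of ULC structures with the same arities, indexed by a standard Borel space, is \emph{Borel} if there are dense sequences $(e^z_i)_{i\in\omega}$ in the $M_z$ such that the values of $d$ and the $P_j$ at the $e^z_i$ are Borel functions of $z$.

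\section{Describing locally compact groups by metric structures}

In this section we assign a ULC structure $M_G$ to each expanded group~$G$. We write $\|\cdot\|$ for the supremum norm.

\begin{definition}
A \emph{gauge} on $G$ is a continuous function $\ell\colon G\to[0,1]$ such that for all $g,h\in G$:
\begin{itemize}
\item[(G1)] $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$;
\item[(G2)] the set $\{\ell<1\}$ is relatively compact;
\item[(G3)] if $\ell(g)<1$, then $g=g'g''$ for some $g',g''$ with $\ell(g'),\ell(g'')\le\frac12$;
\item[(G4)] if $\ell(g)<\frac12$, then $\ell(g^2)\ge\frac32\ell(g)$.
\end{itemize}
\end{definition}

Condition (G4) is a form of the escape property of Gleason metrics \cite{Tao}, which also underlies Rosendal's minimal metrics \cite{Rosendal}. A gauge is allowed to vanish on a nontrivial subgroup.

\begin{lemma}\label{lem:exist}
For each neighbourhood $V$ of $1$ there is a gauge $\ell$ such that $\{\ell<1\}\sub V$.
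\end{lemma}

\begin{proof}
We may assume that $V$ is open and relatively compact. Take $H,N$ from Theorem~\ref{thm:GY}, and put a left-invariant Riemannian metric on $H/N$. Let $|y|$ be the distance of $y$ from the identity, with $|y|=\infty$ outside the identity component. For $\xi$ in the Lie algebra, $|\exp\xi|/\|\xi\|\to1$ as $\xi\to0$, and $(\exp\xi)^2=\exp2\xi$. So there is $\rho>0$ such that $|y|<\rho$ implies $|y^2|\ge\frac32|y|$. Since $N$ is a compact subset of $V$, we can decrease $\rho$ so that $|gN|<\rho$ implies $g\in V$.

Let $\ell(g)=\min(1,|gN|/\rho)$ for $g\in H$, and $\ell(g)=1$ otherwise. Then $\ell$ is continuous and satisfies (G1), (G2) and (G4). For (G3), cut a path of length less than $\rho$ from the identity to $gN$ into two halves.
\end{proof}

For a neighbourhood $V$ of $1$ and a compact set $Q\sub G$, let $\mathcal L(V,Q)$ be the set of gauges $\ell$ such that $\ell\le\frac13$ on $V$ and $\ell=1$ outside $Q$.

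\begin{lemma}\label{lem:compact}
\textup{(i)} If $\ell\in\mathcal L(V,Q)$ and $g^{2^j}\in V$ for all $j<k$, then $\ell(g)\le(2/3)^k$.

\textup{(ii)} $\mathcal L(V,Q)$ is compact in the supremum norm.

\textup{(iii)} For each gauge $\ell$, the gauges $\ell'$ with $\|\ell'-\ell\|\le\frac14$ form a compact set.
\end{lemma}

\begin{proof}
(i) Applying (G4) $k$ times gives $1\ge\ell(g^{2^k})\ge(3/2)^k\ell(g)$.

(ii) By (G1) we have $|\ell(hg)-\ell(h)|\le\ell(g)$. So (i) shows that $\mathcal L(V,Q)$ is equicontinuous, and by the Arzel\`a--Ascoli theorem it is relatively compact. Suppose that $\ell_m\in\mathcal L(V,Q)$ and $\ell_m\to\ell$ uniformly. All the required conditions other than (G3) clearly pass to $\ell$. If $\ell(g)<1$, then for large $m$ we have $g=g'_mg''_m$ with $\ell_m(g'_m),\ell_m(g''_m)\le\frac12$. Both factors lie in $Q$, so a convergent subsequence yields (G3) for $\ell$.

(iii) Let $V=\{\ell<\frac1{12}\}$, and let $Q$ be the product of the compact set $\{\ell\le\frac34\}$ with itself. Any such $\ell'$ is at most $\frac13$ on $V$. Since $\{\ell'\le\frac12\}\sub\{\ell\le\frac34\}$, (G3) for $\ell'$ gives $\{\ell'<1\}\sub Q$. So the set in question is a closed subset of $\mathcal L(V,Q)$.
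\end{proof}

For a gauge $\ell$ and $a\in G$, define a compactly supported function on $G$ by
\[ x_{\ell,a}(g)=1-\ell(a^{-1}g). \]
Let $X_G$ be the set of all these functions, with the metric $d(x,y)=16\|x-y\|$. The \emph{basic relations} of $G$ are the graph of multiplication, the diagonals $\Delta_n=\{(g,\dots,g)\colon g\in G\}\sub G^n$ for $n\ge1$, and the given relations $R_j$. For a basic relation $R\sub G^n$ let
\[ P_R(x_1,\dots,x_n)=\sup_{(g_1,\dots,g_n)\in R}\ \min_i x_i(g_i), \]
where $\sup\emptyset=0$. We define $M_G=(X_G,d,(P_R)_R)$.

\begin{lemma}\label{lem:ULC}
$M_G$ is a ULC structure.
\end{lemma}

\begin{proof}
The set $X_G$ is a nonempty bounded subset of the separable space $C_0(G)$, and the $P_R$ are $1$-Lipschitz. Fix $\ell,a$, and suppose that $d(x_{\ell,a},x_{\ell',a'})\le2$, that is, $\|x_{\ell,a}-x_{\ell',a'}\|\le\frac18$. Evaluating at $a'$ gives $\ell(a^{-1}a')\le\frac18$. Evaluating at $a'g$ then gives
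\[ |\ell'(g)-\ell(g)|\le|\ell'(g)-\ell(a^{-1}a'g)|+\ell(a^{-1}a')\le\tfrac14. \]
By (G2) and Lemma~\ref{lem:compact}(iii), the pair $(\ell',a')$ is confined to a compact set. The map $(\ell',a')\mapsto x_{\ell',a'}$ is continuous, because
\begin{equation}\label{eq:cont}
\|x_{\ell',a'}-x_{\ell'',a''}\|\le\|\ell'-\ell''\|+\ell'(a'^{-1}a'').
\end{equation}
So the closed ball of radius $2$ about $x_{\ell,a}$ lies in a compact subset of $X_G$.
\end{proof}

\begin{lemma}\label{lem:recover}
Expanded groups $G,H$ are isomorphic if and only if $M_G\cong M_H$.
\end{lemma}

\begin{proof}
The definition of $M_G$ involves no choices, which gives the implication from left to right.

For $x\in X_G$ let $K(x)=\{x\ge\frac12\}$, a compact set with nonempty interior. By Lemma~\ref{lem:exist}, for each neighbourhood $O$ of a point $g$ there is $x$ with $g\in K(x)\sub O$. A positive supremum in the definition of $P_R$ is attained, since $R$ is closed and the $x_i$ have compact support. Hence
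\begin{equation}\label{eq:meet}
P_R(x_1,\dots,x_n)\ge\tfrac12\iff R\cap\bigl(K(x_1)\times\dots\times K(x_n)\bigr)\ne\emptyset.
\end{equation}
Call $\mathcal S\sub X_G$ \emph{centred} if $P_{\Delta_n}(x_1,\dots,x_n)\ge\frac12$ for all $n$ and all $x_1,\dots,x_n\in\mathcal S$. Each set $\mathcal S_g=\{x\colon g\in K(x)\}$ is centred, and by \eqref{eq:meet} and compactness every centred set is contained in one of them. Moreover, $\mathcal S_g\sub\mathcal S_h$ implies $g=h$. So $g\mapsto\mathcal S_g$ is a bijection from $G$ onto the maximal centred sets.

An isomorphism $\Phi\colon M_G\to M_H$ therefore induces a bijection $\phi\colon G\to H$ such that $\phi(K(x))=K(\Phi x)$ for all $x$. As a basic relation $R$ is closed, \eqref{eq:meet} shows that $(g_1,\dots,g_n)\in R$ if and only if $P_R(x_1,\dots,x_n)\ge\frac12$ for all choices of $x_i\in\mathcal S_{g_i}$. So $\phi$ is a group isomorphism that preserves the $R_j$.

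Given a neighbourhood $O$ of $1$ in $H$, choose $x$ such that $K(\Phi x)^{-1}K(\Phi x)\sub O$. Then $\phi$ maps the neighbourhood $K(x)^{-1}K(x)$ of $1$ into $O$. So $\phi$ is continuous, and by symmetry so is its inverse.
\end{proof}

\begin{lemma}\label{lem:Borel}
The family $(M_G)$ is Borel.
\end{lemma}

\begin{proof}
Choose a dense sequence $(g_i)$ in $G$ as a Borel function of $G$. Let $W$ be the free group on countably many generators, and let $w^G$ be the value of $w\in W$ at $(g_i)$. We code a gauge $\ell$ by the point $u\in[0,1]^W$ with $u(w)=\ell(w^G)$.

Let $r\ge1$ be the least integer such that $\{g\in G\colon\partial(g,1)<2/r\}$ is totally bounded; this is a Borel function of $G$. Since $G$ is locally compact, it is complete for $\partial$. For $t\ge1$ let
\[ V_t=\{g\in G\colon\partial(g,1)<1/t\},\qquad Q_t=\{g\in G\colon\exists i<t\ \partial(g,g_i)\le1/r\}. \]
Each $Q_t$ is compact, and each gauge belongs to $\mathcal L(V_t,Q_t)$ for some $t$. We claim that $u$ codes a member of $\mathcal L(V_t,Q_t)$ if and only if the following hold.
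\begin{itemize}
\item[(a)] $u$ satisfies (G1) and (G4) as a function on $W$.
\item[(b)] $u(w)\le\frac13$ if $w^G\in V_t$, and $u(w)=1$ if $w^G\notin Q_t$.
\item[(c)] For each $k$, if $\partial(w^G,1)<2^{-k}/t$ then $u(w)\le(2/3)^k$.
\item[(d)] If $u(w)<1$, then $\inf_{v\in W}\max\bigl(u(v),u(v^{-1}w)\bigr)\le\frac12$.
\end{itemize}
These conditions are necessary; for (c) use Lemma~\ref{lem:compact}(i) and the inequality $\partial(g^m,1)\le m\,\partial(g,1)$. Conversely, by (a) and (c), $w^G\mapsto u(w)$ is well defined and uniformly continuous. So it extends to a continuous function $\ell$ on $G$. By density, $\ell$ satisfies (G1) and (G4), is at most $\frac13$ on $V_t$, and equals $1$ outside $Q_t$. If $\ell(g)<1$, then (d) and density give $h_m\in Q_t$ such that $\ell(h_m)$ and $\ell(h_m^{-1}g)$ are at most $\frac12+\frac1m$. A limit point of the $h_m$ witnesses (G3).

Thus the pairs $(G,u)$ such that $u$ codes a member of $\mathcal L(V_t,Q_t)$ form a Borel set. By Lemma~\ref{lem:compact}(ii) its sections are compact, and the coding map is a homeomorphism of $\mathcal L(V_t,Q_t)$ onto the section at $G$. By the facts in Subsection~\ref{ss:space}, we can choose dense sequences in the nonempty sections in a Borel way. Merging them over all $t$, we obtain codes for a sequence $(\ell_m)$ that is norm dense among the gauges on $G$.

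The value $\ell_m(g)$ is a Borel function of the pair $(G,g)$ with $g\in G$: it is $\lim_k\ell_m(w_k^G)$, where $w_k$ is the first word with $\partial(w_k^G,g)<2^{-k}$. By \eqref{eq:cont} the functions $x_{\ell_m,g_i}$ are dense in $X_G$. The suprema that define $d$ and $P_R$ can be taken over dense sequences in $G$ and $R$, again chosen in a Borel way. So their values at these functions are Borel in $G$.
\end{proof}

\section{An upper bound on the complexity of isomorphism between locally compact groups}

\begin{theorem}\label{thm:main}
Isomorphism between locally compact Polish groups is Borel equivalent to $\GI$. The same is true for compact Polish groups, and for expanded groups with any fixed countable list of arities.
\end{theorem}

\begin{proof}
The upper bounds follow from Lemmas~\ref{lem:ULC}--\ref{lem:Borel} and Proposition~\ref{prop:ULC} below. The lower bounds hold already for profinite groups with empty relations, by \cite{Nies} or by Theorem~\ref{thm:hard}.
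\end{proof}

For instance, countable structures classify locally compact rings up to isomorphism, and continuous actions of a fixed countable group by automorphisms of locally compact groups up to conjugacy by a group isomorphism.

\begin{proposition}\label{prop:ULC}
For a Borel family $(M_z)$ of ULC structures, the relation $M_z\cong M_{z'}$ is classifiable by countable structures.
\end{proposition}

This is a special case of the theorem of Malicki \cite[Theorem 4.6]{Malicki}, who works with continuous infinitary logic. The proof below is independent of his. The cells that we use, and the shape of the final back-and-forth argument, are modelled on Hjorth's analysis of local orbits \cite[Chapter 6]{Hjorth}. The main work is in Lemma~\ref{lem:small}.

\subsection{Types and components}
Let $M=(X,d,(P_j)_j)$ be a ULC structure. \emph{Formulas} are built from rational constants and the symbols $d,P_j$ applied to variables, using $+$, $-$, $\max$ and the quantifier $\sup$. Thus $\min$, $\inf$ and absolute values are also available. Let $\Fml_n$ be the countable set of formulas with free variables among $v_0,\dots,v_{n-1}$. Each of them defines a bounded Lipschitz function on $X^n$. The \emph{type} of $\bar a\in X^n$ is
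\[ \tp(\bar a)=(\varphi(\bar a))_{\varphi\in\Fml_n}\in\RR^{\Fml_n}, \]
and $\tp$ is continuous for the product topology. A partial map from $X$ to $X$ is \emph{elementary} if it preserves the types of all tuples in its domain. Elementary maps are isometric, and the elementary permutations of $X$ are the automorphisms of $M$.

A \emph{component} of $X$ is a class of the equivalence relation of being joined by a $1$-chain. Components are clopen. Let $\langle\bar a\rangle$ be the union of the components that contain an entry of $\bar a$.

\begin{lemma}\label{lem:elem}
\textup{(i)} If $\tp(\bar a)=\tp(\bar b)$, there is an elementary map $\alpha$ with domain $\langle\bar a\rangle$ such that $\alpha\bar a=\bar b$.

\textup{(ii)} An elementary map defined on a component sends it onto a component.
\end{lemma}

\begin{proof}
(i) Let $n$ be the length of $\bar a$, and suppose that $d(c,a_i)<1$ for some $i$. Given finitely many $\varphi_k\in\Fml_{n+1}$ and rationals $r_k$ with $|\varphi_k(\bar a,c)-r_k|<\eps$, the formula $\inf_{v_n}\max_k|\varphi_k-r_k|$ has a value below $\eps$ at $\bar a$, and hence at $\bar b$. So there are $c_m$ with $\tp(\bar b,c_m)\to\tp(\bar a,c)$. Eventually $d(c_m,b_i)<1$, so the $c_m$ have a limit point $c'$. Then $\tp(\bar b,c')=\tp(\bar a,c)$.

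Now list a countable dense subset of $\langle\bar a\rangle$, inserting chains so that each point is at distance less than $1$ from an earlier point or from an entry of $\bar a$. Extend the map $\bar a\mapsto\bar b$ along this list, and then by continuity.

(ii) Let $\alpha$ be elementary on a component $Y$, let $a\in Y$, and let $Y'$ be the component of $\alpha a$. Clearly $\alpha(Y)\sub Y'$. By (i) there is an elementary $\beta\colon Y'\to Y$ with $\beta\alpha a=a$. Let $B_k$ be the set of points joined to $a$ by a $1$-chain with at most $k$ steps. If $B_k$ is covered by finitely many balls of radius $1$, then the concentric balls of radius $2$ cover $B_{k+1}$. So each $\overline{B_k}$ is compact, by induction. The map $\beta\alpha$ sends $\overline{B_k}$ isometrically into itself, hence onto itself. Therefore $\beta\alpha(Y)=Y$. Since $\beta$ is injective, $\alpha(Y)=Y'$.
\end{proof}

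\subsection{The countable structure of cells}
A \emph{label} is a triple $(n,U,\delta)$, where $n\ge1$, $\delta>0$ is rational, and $U\sub\RR^{\Fml_n}$ is a basic open set, given by confining finitely many coordinates to open intervals with rational endpoints. We say that $(n',U',\delta')$ \emph{refines} $(n,U,\delta)$ if $n'\ge n$, $\delta'\le\delta$, and each member of $U'$ restricts to a member of $U$.

Let $X_U=\{\bar a\in X^n\colon\tp(\bar a)\in U\}$. A \emph{cell} with label $(n,U,\delta)$ is a class of the equivalence relation on $X_U$ of being joined by a $\delta$-chain inside $X_U$. We regard the label as part of the cell. Cells are open, so there are only countably many. For cells $C',C$, where $C\sub X^n$, write $C'\sqsubseteq C$ if the label of $C'$ refines the label of $C$ and $\bar c\uhr n\in C$ for some $\bar c\in C'$. In that case $\bar c\uhr n\in C$ for \emph{all} $\bar c\in C'$, since chains restrict to chains.

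Let $\mathcal A(M)$ be the countably infinite structure whose domain is the set of cells, with the relation $\sqsubseteq$ and a unary predicate for each label. An isomorphism $M\to N$ induces an isomorphism $\mathcal A(M)\to\mathcal A(N)$. In particular $\Aut(M)$ acts on $\mathcal A(M)$.

A cell $C$ consisting of tuples of length at least $p$ is called \emph{$(p,\eps)$-small} if for all $\bar c,\bar c'\in C$ there is $\alpha\in\Aut(M)$ with $d(\alpha\bar c\uhr p,\bar c'\uhr p)<\eps$.

\begin{lemma}\label{lem:small}
For each $\bar a\in X^p$ and $\eps>0$, some extension of $\bar a$ lies in a $(p,\eps)$-small cell.
\end{lemma}

\begin{proof}
We may assume that $\eps<1$. Choose tuples $\bar a=\bar a_0,\bar a_1,\dots$, each extending the previous one, whose entries together are dense in $X$. The sets $Y_m=\langle\bar a_m\rangle$ increase and cover $X$.

Consider the elementary maps $\beta$ with domain $Y_m$ such that
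\[ d(\beta\bar a_m,\bar a_m)<2^{-m}. \]
By Lemma~\ref{lem:elem}(ii), such a map sends each component in $Y_m$ onto itself, and its inverse is again such a map. Let $H_m$ be the group of permutations of $Y_m$ that these maps generate. For $m'\ge m$, restriction maps $H_{m'}$ into $H_m$.

For $k\le m$, each point $\beta_1\cdots\beta_j\bar a_k$ of the orbit $H_m\bar a_k$, where the $\beta_i$ are generators, is joined to $\bar a_k$ by a $2^{-m}$-chain inside the orbit. Indeed, the points $\beta_1\cdots\beta_i\bar a_k$ for $0\le i\le j$ form such a chain.

\medskip\noindent\emph{Claim 1. For each $k$ and $0<\eta<\frac12$ there is $m>k$ such that, for all $m'\ge m$ and all $\bar c\in H_m\bar a_k$, we have $d(\bar c,H_{m'}\bar a_k)<\eta$.}

\smallskip
For $m>k$ let $K_m$ be the closure of $\{\bar c\in H_m\bar a_k\colon d(\bar c,\bar a_k)<1\}$. These are decreasing nonempty compact sets. Choose $m>k$ such that $K_m$ lies in the open $\eta$-neighbourhood of their intersection. Let $m'\ge m$ and $O=H_{m'}\bar a_k$. The intersection is contained in $\overline O$, so each point of $K_m$ is at distance less than $\eta$ from $O$.

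Suppose that $\bar c\in H_m\bar a_k$ and $d(\bar c,O)<1$. Choose $\beta\in H_{m'}$ with $d(\bar c,\beta\bar a_k)<1$. Then $\beta^{-1}\bar c\in K_m$. As $\beta$ is an isometry that preserves $O$, we get $d(\bar c,O)=d(\beta^{-1}\bar c,O)<\eta$. So on $H_m\bar a_k$ the function $d(\cdot,O)$ takes no value in $[\eta,1)$. It vanishes at $\bar a_k$, and it changes by less than $\frac12$ in each step of a $2^{-m}$-chain. Hence it is below $\eta$ on the whole orbit.

\medskip\noindent\emph{Claim 2. There is $m$ such that for each $\beta\in H_m$ some $\alpha\in\Aut(M)$ satisfies $d(\alpha\bar a,\beta\bar a)<\eps/4$.}

\smallskip
Let $k_0=0$, and let $k_{i+1}>k_i$ be given by Claim~1 for $k_i$ and $\eta_i=2^{-i-3}\eps$. Put $m=k_1$. Starting from $\beta_0=\beta\in H_{k_1}$, use Claim~1 to choose $\beta_{i+1}\in H_{k_{i+2}}$ such that
\[ d(\beta_{i+1}\bar a_{k_i},\beta_i\bar a_{k_i})<\eta_i. \]
Each point of $X$ is in the domain of almost all $\beta_i$. The $\beta_i$ are isometric and converge on a dense set, so they converge pointwise on $X$. The limit $\alpha$ is elementary and maps each component into itself. By Lemma~\ref{lem:elem}(ii) it is surjective, so it is an automorphism. Finally, $d(\alpha\bar a,\beta\bar a)<\sum_i\eta_i=\eps/4$.

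\medskip\noindent\emph{Claim 3. For each $m$ and each rational $\eta$ with $0<\eta<2^{-m-1}$, there is a cell $C\ni\bar a_m$ such that $d(\bar c,H_m\bar a_m)<\eta$ for all $\bar c\in C$.}

\smallskip
Write $O=H_m\bar a_m$, and let $B$ be the closed ball of radius $2\eta$ about $\bar a_m$. By Lemma~\ref{lem:elem}(i), each tuple in $B$ with the same type as $\bar a_m$ is the image of $\bar a_m$ under a generator of $H_m$, and so lies in $O$. Hence the compact set
\[ \{\tp(\bar c)\colon\bar c\in B,\ d(\bar c,O)\ge\eta\} \]
does not contain $\tp(\bar a_m)$. Choose a basic open set $U\ni\tp(\bar a_m)$ disjoint from it.

Suppose that $\bar c\in X_U$ and $d(\bar c,O)<2\eta$. Choose $\beta\in H_m$ with $d(\bar c,\beta\bar a_m)<2\eta$. The entries of $\bar c$ lie in $Y_m$, and $\beta^{-1}\bar c\in B\cap X_U$. So $d(\bar c,O)=d(\beta^{-1}\bar c,O)<\eta$. It follows that an $\eta$-chain in $X_U$ starting at $\bar a_m$ stays at distance less than $\eta$ from $O$. We let $C$ be the cell of $\bar a_m$ whose label is given by $U$ and $\eta$.

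\medskip
To finish, take $m$ from Claim~2, and take $C$ from Claim~3 with $\eta<\eps/4$. For $\bar c,\bar c'\in C$ there are then automorphisms $\alpha,\alpha'$ with $d(\alpha\bar a,\bar c\uhr p)<\eps/2$ and $d(\alpha'\bar a,\bar c'\uhr p)<\eps/2$. The automorphism $\alpha'\alpha^{-1}$ shows that $C$ is $(p,\eps)$-small.
\end{proof}

If we shrink $U$ and $\delta$ in the label of a small cell containing $\bar b$, the new cell of $\bar b$ is a subset of the old one, and so is still small.

\subsection{Proof of Proposition~\ref{prop:ULC}}
We first check that a copy of $\mathcal A(M_z)$ with domain $\omega$ can be obtained from $z$ in a Borel way. Call a tuple \emph{special} if its entries are among the $e^z_i$. The value of a formula at a special tuple is Borel in $z$, because the quantifiers may be restricted to the $e^z_i$. Each cell is open, and so contains a special tuple. Since $X_U$ is open and chains are defined by strict inequalities, two special tuples lie in the same cell if and only if they are joined by a $\delta$-chain of special tuples in $X_U$. This is a Borel condition on $z$. We represent each cell by its label and the first special tuple in it. The relation $\sqsubseteq$ can be tested on these representatives, so it is Borel as well.

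It remains to show that $\mathcal A(M)\cong\mathcal A(N)$ implies $M\cong N$. Fix dense sequences $(e_i)$ in $M$ and $(e'_i)$ in $N$, and a list $\varphi_0,\varphi_1,\dots$ of all formulas. We define numbers $p_0\le n_0<p_1\le n_1<\cdots$, tuples $\bar a_s$ in $M$ and $\bar b_s$ in $N$, and cells $C_s\ni\bar a_s$ and $D_s\ni\bar b_s$ with a common label $(n_s,U_s,\delta_s)$, such that the following hold.
\begin{enumerate}
\item Some isomorphism $\mathcal A(M)\to\mathcal A(N)$ sends $C_s$ to $D_s$.
\item If $i\le s$ and $\varphi_i\in\Fml_{n_s}$, then $U_s$ confines the coordinate $\varphi_i$ to an interval of length at most $2^{-s}$.
\item For even $s$, the points $e_0,\dots,e_s$ occur in $\bar a_s\uhr p_s$, and $C_s$ is $(p_s,2^{-s})$-small. For odd $s$, the points $e'_0,\dots,e'_s$ occur in $\bar b_s\uhr p_s$, and $D_s$ is $(p_s,2^{-s})$-small.
\item $d(\bar a_{s+1}\uhr p_s,\bar a_s\uhr p_s)<2^{-s}$ and $d(\bar b_{s+1}\uhr p_s,\bar b_s\uhr p_s)<2^{-s}$.
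\end{enumerate}
To begin, let $p_0=1$ and apply Lemma~\ref{lem:small} to $(e_0)$. After shrinking the label we have $\bar a_0$ and $C_0$ satisfying (2) and (3). Let $D_0$ be the image of $C_0$ under some isomorphism $\mathcal A(M)\to\mathcal A(N)$, and let $\bar b_0\in D_0$.

Suppose that stage $s$ is complete and $s$ is even; the odd case is symmetric. Append $e'_0,\dots,e'_{s+1}$ to $\bar b_s$, and let $p_{s+1}$ be the length of the result. By Lemma~\ref{lem:small} it extends to a tuple $\bar b_{s+1}$ in a $(p_{s+1},2^{-s-1})$-small cell $D_{s+1}$. We shrink the label so that it satisfies (2) and refines the label of $D_s$. Then $D_{s+1}\sqsubseteq D_s$.

Let $\Phi$ witness (1) for $s$, and put $C=\Phi^{-1}(D_{s+1})$, so that $C\sqsubseteq C_s$. Pick $\bar c\in C$. Both $\bar c\uhr n_s$ and $\bar a_s$ lie in $C_s$. By (3) there is $\alpha\in\Aut(M)$ with $d(\alpha\bar c\uhr p_s,\bar a_s\uhr p_s)<2^{-s}$. Let $\bar a_{s+1}=\alpha\bar c$ and $C_{s+1}=\alpha(C)$. Then (4) holds, and $\Phi\circ\alpha^{-1}$ witnesses (1) for $s+1$.

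By (4), the $i$-th entries of $\bar a_s$ and $\bar b_s$ converge to points $a^*_i$ and $b^*_i$. For $i<p_s$ these limits are within $2^{1-s}$ of the entries at stage $s$. So by (3) the sequences $(a^*_i)$ and $(b^*_i)$ are dense in $M$ and $N$. By (2) and continuity, each formula has the same value at $(a^*_0,a^*_1,\dots)$ as at $(b^*_0,b^*_1,\dots)$. Since both spaces are complete, $a^*_i\mapsto b^*_i$ extends to an isomorphism $M\to N$. \qed

\section{Isomorphism is Borel complete for closed subgroups of a power of any finite nonabelian group}

\begin{theorem}\label{thm:hard}
Let $F$ be a finite nonabelian group. There is a Borel map $\Gamma\mapsto G_\Gamma$ from graphs on $\omega$ to closed subgroups of $F^\omega$ such that the following are equivalent: $\Gamma\cong\Gamma'$; the groups $G_\Gamma$ and $G_{\Gamma'}$ are topologically isomorphic; they are isomorphic as abstract groups.
\end{theorem}

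\begin{proof}
Passing to a subgroup, we may assume that all proper subgroups of $F$ are abelian. Then $F$ is solvable by Miller and Moreno \cite{MM}. So for some prime $q$ there is an epimorphism $\chi\colon F\to(\FF_q,+)$. Its kernel $A$ is an abelian maximal subgroup. Since $F$ is nonabelian, no element outside $A$ centralizes $A$, and the centralizer of each $a\in A\setminus Z(F)$ equals $A$. In particular $A\not\sub Z(F)$.

We first code $\Gamma$ by a set of linear forms. Let $\Gamma^*$ be the bipartite graph on the disjoint union $I=\omega\sqcup[\omega]^2\sqcup(\omega\times\omega)$ with the following edges: each $(u,i)\in\omega\times\omega$ is joined to $u$, and $\{u,v\}\in[\omega]^2$ is joined to $u$ and $v$ if it is an edge of $\Gamma$. The vertices of infinite degree are those in $\omega$. Let $\xi_v$ for $v\in I$ be the coordinate forms on $\FF_q^I$, and let
\[ S=\{\xi_v\colon v\in I\}\cup\{\xi_v+\xi_w\colon vw\text{ is an edge of }\Gamma^*\}. \]
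No two members of $S$ are proportional. By a \emph{line} we mean a linearly dependent subset of $S$ of size three.

\medskip\noindent\emph{Claim 1. The set $S$ together with its lines determines $\Gamma$ up to isomorphism.}

\smallskip
In the dependence relation of a line all three coefficients are nonzero, so each coordinate that occurs must occur in at least two of the forms. Three edge forms would then form a triangle, which $\Gamma^*$ does not have. Two edge forms and a coordinate form are impossible, as two distinct edges have a symmetric difference of size at least two. Three coordinate forms are independent. So the lines are exactly the sets $\{\xi_v,\xi_w,\xi_v+\xi_w\}$ where $vw$ is an edge of $\Gamma^*$. The members of $S$ on infinitely many lines are therefore the $\xi_u$ with $u\in\omega$. Distinct $u,v\in\omega$ are adjacent in $\Gamma$ if and only if some line through $\xi_u$ meets some line through $\xi_v$. This proves the claim.

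\medskip
Now let
\[ G_\Gamma=\{f\in F^{S\times\omega}\colon\exists\tau\in\FF_q^I\ \forall s\in S\ \forall i\in\omega\ \ \chi(f_{s,i})=s(\tau)\}. \]
This is a closed subgroup. The witness $\tau=\tau(f)$ is unique, and $f\mapsto\tau(f)$ is an epimorphism onto $\FF_q^I$ with kernel $A^{S\times\omega}$. Enumerating $S\times\omega$ in a Borel way turns $G_\Gamma$ into a subgroup of $F^\omega$. Its projection to finitely many coordinates depends only on the finitely many forms involved, so $\Gamma\mapsto G_\Gamma$ is Borel. Isomorphic graphs give topologically isomorphic groups, by a permutation of coordinates.

For $s\in S$ let $K_s=\{f\in G_\Gamma\colon s(\tau(f))=0\}$. These are pairwise distinct subgroups of index $q$.

\medskip\noindent\emph{Claim 2. The $K_s$ are exactly the centralizers of elements of $G_\Gamma$ that have index $q$.}

\smallskip
Let $g\in G_\Gamma$. Suppose first that $\tau(g)\ne0$, and choose $s$ with $s(\tau(g))\ne0$. For each $i$ we have $g_{s,i}\notin A$, so conjugation by a suitable element of $A^{S\times\omega}$ changes $g$ at the coordinate $(s,i)$ and nowhere else. Hence the centralizer of $g$ has infinite index.

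Suppose now that $\tau(g)=0$, so that all entries of $g$ lie in $A$. Let $S_g$ be the set of $s$ such that $g_{s,i}\notin Z(F)$ for some $i$. An element $f$ commutes with $g$ if and only if $f_{s,i}\in A$ whenever $g_{s,i}\notin Z(F)$. So the centralizer of $g$ is $\bigcap_{s\in S_g}K_s$. It has index $q$ exactly when $S_g$ is a singleton. Every singleton occurs, because $A\not\sub Z(F)$. This proves the claim.

\medskip
Three distinct forms $s,s',s''\in S$ form a line if and only if $K_s\cap K_{s'}\sub K_{s''}$. So by Claim~2 the abstract group $G_\Gamma$ determines $S$ with its lines, and by Claim~1 it determines $\Gamma$ up to isomorphism.
\end{proof}

The hypothesis that $F$ is nonabelian is necessary, as the next result shows. Recall that a variety is the class of all groups satisfying a given set of laws.

\begin{corollary}\label{cor:var}
Let $\mathcal V$ be a variety of groups. If $\mathcal V$ has finite exponent and all its finite members are abelian, then the compact Polish groups in $\mathcal V$ fall into countably many isomorphism types. Otherwise, isomorphism between them is Borel equivalent to $\GI$.
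\end{corollary}

\begin{proof}
Laws can be tested on a dense sequence, so the compact groups in $\mathcal V$ form a Borel set. By Theorem~\ref{thm:main}, their isomorphism relation is Borel reducible to $\GI$.

If $\mathcal V$ contains a finite nonabelian group $F$, it contains all subgroups of $F^\omega$, and Theorem~\ref{thm:hard} gives the converse reduction. If $\mathcal V$ does not have finite exponent, it contains all abelian groups. Paolini and Shelah \cite{PS} showed that $\GI$ is Borel reducible to isomorphism of countable torsion-free abelian groups. Pontryagin duality, which sends $\mathbb Z^{(\omega)}/B$ to the annihilator of $B$ in $(\RR/\mathbb Z)^\omega$, is Borel. So we again obtain the converse reduction.

In the remaining case, let $G\in\mathcal V$ be compact. By the Peter--Weyl theorem $G$ is an inverse limit of compact Lie quotients. These have finite exponent, so they are finite, and hence abelian. Thus $G$ is the dual of a countable abelian group of finite exponent. By Pr\"ufer's theorem such a group is a direct sum of cyclic groups of bounded order, and there are only countably many of these up to isomorphism.
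\end{proof}

\end{document}
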